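# Hilbert's third problem for semialgebraic sets and the Kontsevich–Zagier rules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify plane semialgebraic sets up to area-preserving semialgebraic bijections by a Dehn invariant built from generalised Jacobians. Over the real algebraic numbers, area is the only invariant. This proves the geometric Kontsevich–Zagier conjecture of Cresson and Viu-Sos for plane sets. It also shows that every equality between one-variable algebraic integrals follows from additivity and one-variable substitutions. In all dimensions we construct a complete invariant of stable equidecomposability, and we prove that the elementary, geometric and effective formal period conjectures are equivalent.

## 1. Introduction

Fix a real closed subfield $R\subset\mathbb R$ and put $C=R(i)$. The main cases are $R=\mathbb R$ and the field $\mathbb R_{\rm alg}$ of real algebraic numbers. All semialgebraic sets and maps are defined over $R$. *Nash* means analytic and semialgebraic, and $J\varphi$ is the Jacobian determinant of $\varphi$. When cutting sets in $\mathbb R^n$, we neglect subsets of dimension less than $n$.

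### The problems

Two semialgebraic sets $A,B\subset\mathbb R^n$ of finite volume are **equidecomposable**, written $A\sim B$, if they can be cut into finitely many open semialgebraic pieces that correspond under Nash diffeomorphisms with Jacobian $\pm1$. Let $\mathcal S_n$ be the abelian group generated by such sets, modulo additivity and $\sim$. Put $\mathcal S=\varinjlim\mathcal S_n$, with transition maps $A\mapsto A\times[0,1]$.

We compare these groups with three others.

**Elementary integrals** [KZ]. The group $\mathcal I_n$ is generated by pairs $(U,f)$, where $f$ is an absolutely integrable semialgebraic function on $U\subset\mathbb R^n$. The relations are:

- **(R1)** additivity in $U$ and in $f$;
- **(R2)** $(\varphi U,f)=(U,(f\circ\varphi)|J\varphi|)$ for Nash diffeomorphisms $\varphi$ of open sets.

The group $\mathcal{KZ}$ is $\bigoplus_{n\ge0}\mathcal I_n$ modulo the Newton–Leibniz rule:

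- **(R3)** $(Z,\partial_tF)=(U,F|_{t=b}-F|_{t=a})$, where $F$ is Nash on an open cell $Z=\{x\in U,\ a(x)<t<b(x)\}$ and $\partial_tF$ is integrable. Boundary values are limits.

**Compact sets** [CV]. The group $\mathcal K$ is generated by compact $d$-dimensional semialgebraic sets $K\subset\mathbb R^d$, for all $d\geq1$. The relations are additivity, $[K\times[0,1]]=[K]$, and $[\varphi K]=[K]$ for Nash diffeomorphisms with Jacobian $1$ defined *on a neighbourhood of $K$*.

**Effective formal periods** [Ko], [HM, §13.1]. The $C$-vector space $\widetilde{\mathcal P}$ is generated by symbols $(X,Y,\zeta,\gamma)$. Here $X$ is a quasi-projective $C$-variety, $Y\subset X$ is closed, $\zeta\in H^n_{\rm dR}(X,Y)$, and $\gamma\in H_n(X(\mathbb C),Y(\mathbb C);\mathbb Q)$. The relations are bilinearity, functoriality, and compatibility with the connecting maps of triples.

For $R=\mathbb R_{\rm alg}$, numerical evaluation is conjectured to be injective on each of $\mathcal{KZ}$, $\mathcal K$ and $\widetilde{\mathcal P}$. These are, respectively, the Kontsevich–Zagier conjecture, the geometric conjecture of Cresson and Viu-Sos, and the effective formal period conjecture. "Effective" means that $2\pi i$ is not inverted.

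Cresson and Viu-Sos also ask for a Dehn invariant on $\mathcal K$. They record that Blass and Schanuel considered the classification up to $\sim$ for $R=\mathbb R$ and regarded it as intractable [CV, §2.2].

### Previous results

Huber and Wüstholz [HW] proved the formal conjecture for curves, using the analytic subgroup theorem and [ABV]. Sertöz, Ouaknine and Worrell [SOW] made the resulting relations computable. These results concern homology classes on complex curves, so Cauchy's theorem is built into their symbols. They do not provide equidecompositions or derivations in one real variable.

In arbitrary dimension, elementary and cohomological periods give the same set of numbers [HM, §12.2]. Ayoub [Ay] presented formal periods by algebraic functions holomorphic near closed polydiscs, modulo Stokes relations. Viu-Sos [Vi] reduced period integrals to volumes of compact sets, and [CV] deduced that the geometric conjecture implies the Kontsevich–Zagier conjecture. The equivalence of the elementary and formal conjectures is often assumed, but I know of no proof in the literature.

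### New results

Call a plane map *triangular* if it has the form
$$(x,y)\mapsto\bigl(\varphi(x),\ \pm y/\varphi'(x)+\psi(x)\bigr).$$

**Theorem A.** *Let $R=\mathbb R_{\rm alg}$.*

1. *Two plane semialgebraic sets of the same finite area are equidecomposable, and triangular maps suffice.*
2. *Evaluation $\mathcal I_1\to\mathbb R$ is injective. Thus equal one-variable integrals are related by additivity and one-variable substitutions alone.*

For general $R$, area does not suffice. In §4 we define an explicit space $\mathcal P_1$ in terms of commutative algebraic groups.

**Theorem B.** *For every $R$ there are isomorphisms $\mathcal I_1\cong\mathcal S_2$ and $D_1:\mathcal S_2\otimes_RC\to\mathcal P_1$. Plane sets $A,B$ of finite area are equidecomposable if and only if $D_1[A]=D_1[B]$, and then triangular maps suffice.*

**Theorem C.** *For every $R$ there are isomorphisms, compatible with evaluation,*
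$$\mathcal K\cong\mathcal S\cong\mathcal{KZ},\qquad D:\mathcal S\otimes_RC\xrightarrow{\ \sim\ }\widetilde{\mathcal P}.$$
*For $A,B\subset\mathbb R^n$ of finite volume, $D[A]=D[B]$ if and only if $A\times[0,1]^m\sim B\times[0,1]^m$ for some $m$.*

**Corollary.** *The three conjectures above are equivalent. The conjecture of Cresson and Viu-Sos holds for compact plane sets.*

We do not prove these conjectures in higher dimensions, nor that one can take $m=0$ when $n\ge3$.

### Method

The starting point is the work of Ivorra and Yamazaki [IY], who present Laumon 1-motives by generators and relations coming from curves with modulus. Their geometric step [IY, §5.5] generates a commutative algebraic group by curves whose tangents span its Lie algebra.

We apply this construction to real arcs. It separates the variables in every invariant differential, which replaces Cauchy's theorem by one-variable substitutions (Lemma 5). Moduli, and hence additive groups, are needed because $y\,dx$ has poles of higher order. In higher dimensions we use Nori's full diagram of pairs in place of curves.

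## 2. Semialgebraic preliminaries

A function is *Nash on $\bar E$* if it extends to a Nash function near the closure of $E$. A *monomial map* is a map
$$p(\xi,x_2,\dots,x_k)=(\xi^{m_1},\xi^{m_2}x_2,\dots,\xi^{m_k}x_k)$$
with integers $m_1\ge1$, $m_i\ge0$ and $\sum m_i\ge2$.

A map on a bounded set is *elementary* if it is a finite composite of factors of two kinds: Nash diffeomorphisms defined near the closure of the set to which they are applied, and monomial maps applied to subsets of $\{\xi>0\}$.

We need the following form of Hironaka's rectilinearisation.

**Lemma 1.** *Let $f_1,\dots,f_l$ be semialgebraic functions on a bounded set $A\subset\mathbb R^k$. Then $A$ is a finite disjoint union of sets $p_j(E_j)$, with $E_j$ bounded and open, $p_j$ elementary, and $Jp_j$ of constant sign on $E_j$, such that:*

- *if $f_i$ is bounded, then $f_i\circ p_j$ is Nash on $\bar E_j$;*
- *if $f_i$ is integrable, then $(f_i\circ p_j)Jp_j$ is Nash on $\bar E_j$.*

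*Proof.* Choose a nonzero polynomial $\Delta$ over $R$ with two properties. First, $A\setminus\{\Delta=0\}$ is a union of components of $\{\Delta\ne0\}$. Second, on this set each $f_i$ is a continuous root of a polynomial whose leading coefficient $a_i$ and discriminant divide $\Delta$.

Embedded resolution gives a composite $\pi:X\to\mathbb A^k_R$ of blow-ups, with smooth centres lying over $\{\Delta=0\}$, such that $\Delta\circ\pi$ has simple normal crossings. Cover the compact set $\pi^{-1}(\bar A)\subset X(\mathbb R)$ by finitely many small Nash coordinate boxes. On a complex polydisc around each closed box, $\Delta\circ\pi$ is a unit times a product of positive powers of coordinates $x_1,\dots,x_r$.

Each orthant, defined by the signs of $x_1,\dots,x_r$, embeds in $A$ or in its complement. Keep those that embed in $A$. On them $\pi$ is elementary, because a smooth blow-up is locally a monomial map in Nash coordinates, and its exceptional coordinate has constant sign on the orthant.

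Substitute $x_h\mapsto\pm x_h^M$ for $h\le r$, and call the composite map $p$. For sufficiently divisible $M$, this kills the monodromy of the roots. The functions $(a_if_i)\circ p$ satisfy monic equations, so they extend holomorphically to the polydisc. Hence $f_i\circ p$ and $(f_i\circ p)Jp$ are analytic functions divided by monomials.

If such a quotient is bounded, or integrable, on an orthant, it has no pole along any face. It is therefore analytic, and hence Nash. Finally, shrink the orthants to sets $E_j$ with disjoint images. ∎

Define $u:\mathcal I_n\to\mathcal S_{n+1}$ by taking the signed region under the graph:
$$u(U,f)=[\{0<t<f(x)\}]-[\{f(x)<t<0\}].$$
It respects (R1) by the shears $(x,t)\mapsto(x,t+g(x))$. It respects (R2) by the maps $(x,t)\mapsto(\varphi x,t/|J\varphi|)$. It is surjective by cell decomposition.

Multiplying $f$ by a positive constant corresponds to stretching $t$, which preserves equidecomposability. So $\ker u$ is an $R$-subspace, and $\mathcal S_{n+1}$ is an $R$-vector space.

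**Lemma 2.** *Every semialgebraic set of finite volume is equidecomposable with a bounded one. If $[A]=[B]$ in $\mathcal S_n$, then $A\sim B$. For $n=2$, both statements also hold when only triangular maps are allowed throughout.*

*Proof.* After cutting and shearing, we have regions under integrable functions. Make their bases bounded by substituting $x_i\mapsto1/x_i$ where $|x_i|>1$. Lemma 1 then makes the integrands bounded as well. This proves the first claim.

Thus $\mathcal S_n$ is the group completion of the monoid of bounded sets modulo $\sim$, under disjoint union of translates. We show that this monoid is cancellative, following Zylev [Zy].

Let $\varphi:A\sqcup E\to B\sqcup E$ be an equidecomposition, with $\operatorname{vol}A>0$. By cancelling small pieces of $E$ one at a time, we may assume $2\operatorname{vol}E<\operatorname{vol}A$. Then $A_0=A\cap\varphi^{-1}B$ has larger volume than $E$. Translating the cubes of a fine grid gives $A_0\sim E\sqcup F$ for some $F$.

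Put $A_1=A\setminus A_0$ and $B_1=B\setminus\varphi A_0$. The map $\varphi$ gives $A_1\sqcup E\sim B_1\sqcup E$. Therefore
$$A\sim A_1\sqcup E\sqcup F\sim B_1\sqcup E\sqcup F\sim B.$$
For $n=2$, all the maps introduced in this proof are triangular. ∎

**Lemma 3.** *The maps $u$ induce an isomorphism $\mathcal{KZ}\cong\mathcal S$.*

*Proof.* To check (R3), cut $Z$ into cells on which $\partial_tF$ has constant sign. The new boundary terms telescope. If $\partial_tF=0$, both sides vanish. Otherwise we may assume $\partial_tF>0$. The substitution $(x,t)\mapsto(x,F)$ gives
$$(Z,\partial_tF)=(\{F|_a<t<F|_b\},1).$$
The image of this element in $\mathcal S$ is $u(U,F|_b-F|_a)$. Rule (R3) with $F=t$ shows that $A\mapsto(A,1)$ is a well-defined inverse. ∎

## 3. Constructing Dehn invariants

An *$n$-chain* is an integer combination of bounded oriented $n$-dimensional Nash cells, modulo subdivision and reversal of orientation. Its support is a compact set. Chains have boundaries, and they push forward under continuous semialgebraic maps compatibly with boundaries. By triangulation, they compute singular homology [HLTV].

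Let $\alpha$ be a complex-valued Nash $n$-form near the support of an $n$-chain $c$. Parametrising the cells of $c$ gives a formal integral
$$I(c,\alpha)\in\mathcal I_n\otimes_RC.$$
By (R1) and (R2), it is well defined, additive in $c$ and linear in $\alpha$. For a Nash map $F$ we have $I(F_*c,\alpha)=I(c,F^*\alpha)$. To see this, cut $c$ into cells on which $F$ is an embedding or has rank less than $n$.

Put $\theta=t\,dx_1\wedge\dots\wedge dx_n$, and orient $\mathbb R^{n+1}$ by $d\theta$. The boundary of a bounded open cell consists of two graphs and a vertical part, on which $\theta$ vanishes. Hence, for every $(n+1)$-chain $b$ in $\mathbb R^{n+1}$,
$$uI(\partial b,\theta)=[b].\tag{1}$$

Every polynomial $n$-form over $R$ is a sum of forms $F^*\theta$ with $F$ polynomial over $R$. It follows that, for polynomial $\alpha$,
$$uI(\partial\sigma,\alpha)=uI(\sigma,d\alpha)\quad\text{in }\mathcal S\otimes_RC.\tag{2}$$
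Indeed, for $\alpha=F^*\theta$ both sides equal $[F_*\sigma]$.

**Proposition 4.** *Fix $n$ and a $C$-vector space $V$. Suppose given elements $\langle c,\alpha\rangle\in V$, for $n$-chains $c$ in any $\mathbb R^N$ and polynomial $n$-forms $\alpha$ over $C$, additive in $c$ and linear in $\alpha$. Assume:*

- **(D1)** *$\langle F_*c,\alpha\rangle=\langle c,F^*\alpha\rangle$ for polynomial maps $F$ over $R$;*
- **(D2)** *$\langle c,\alpha\rangle=0$ if $\alpha$ restricts to zero on the cells of $c$;*
- **(D3)** *$\langle\partial\sigma,\alpha\rangle=0$ if $d\alpha$ restricts to zero on the cells of $\sigma$.*

*Then there is a linear map $D:\mathcal S_{n+1}\otimes_RC\to V$ with $D(uI(c,\alpha))=\langle c,\alpha\rangle$.*

*Proof.* For bounded $A$ put $D[A]=\langle\partial A,\theta\rangle$. This is additive in $A$.

Let $\varphi:A\to B$ be a Nash diffeomorphism of bounded open sets with constant Jacobian $\epsilon=\pm1$. Its graph is a chain $\Gamma$ whose two projections are $A$ and $\epsilon B$. The differential of $\mathrm{pr}_1^*\theta-\epsilon\,\mathrm{pr}_2^*\theta$ vanishes on $\Gamma$. By (D3) and (D1), $D[A]=D[B]$. So $D$ is defined on $\mathcal S_{n+1}$, by Lemma 2.

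An $n$-chain in $\mathbb R^{n+1}$ is a combination of vertical cells and graphs. Each graph differs from the boundary of the signed region under it by cells on which $\theta$ vanishes. Thus (1) and (D2) give the required formula for $\alpha=\theta$. By (D1) it holds for all $\alpha$ over $R$.

The elements $uI(c,\theta)$ generate $\mathcal S_{n+1}$, so the formula shows that $D$ is $R$-linear. Now extend scalars. ∎

## 4. The plane

### The space $\mathcal P_1$

Consider pairs $(G,v)$, where $G$ is a connected commutative algebraic group over $C$ and $v\in\operatorname{Lie}G(\mathbb C)$ satisfies $\exp v\in G(C)$. Morphisms are homomorphisms that respect the vectors. This category is cofiltered: it has products, and two morphisms are equalised by the identity component of the kernel of their difference.

Let $\mathcal P_1$ be the filtered colimit, under pull-back, of the spaces of invariant 1-forms. Every element is then a symbol $[G,v,\omega]$, and
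$$[G,v,\omega]=0\iff \omega|_H=0\text{ for a connected algebraic subgroup }H\text{ with }v\in\operatorname{Lie}H(\mathbb C).\tag{3}$$
Symbols are additive in $v$, as one sees by pulling back along the sum map and the two projections $G\times G\to G$. Evaluation is the map $[G,v,\omega]\mapsto\omega(v)$.

Regard $G(\mathbb C)$ as a Nash manifold over $R$. Its $R$-points form the dense subgroup $G(C)$. For a 1-chain $c$ in $G(\mathbb C)$, let $v(c)\in\operatorname{Lie}G(\mathbb C)$ be the integral of the Maurer–Cartan form over $c$.

**Lemma 5 (separation of variables).** *If $\omega$ is invariant, then $I(c,\omega)\in\mathcal I_1\otimes_RC$ depends on $c$ only through $v(c)$.*

*Proof.* Choose Nash arcs $a_1,\dots,a_d$ through the origin whose tangents form a real basis of $\operatorname{Lie}G(\mathbb C)$. On a small box, the map
$$\Sigma(t_1,\dots,t_d)=a_1(t_1)+\dots+a_d(t_d)$$
is a Nash chart. Since $G$ is commutative and $\omega$ is invariant,
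$$\Sigma^*\omega=f_1(t_1)\,dt_1+\dots+f_d(t_d)\,dt_d.$$
For a 1-cycle $z$ in the box we therefore have
$$I(\Sigma_*z,\omega)=\sum_j I\bigl((t_j)_*z,\ f_j(t)\,dt\bigr)=0,$$
because a compactly supported 1-cycle in an interval is the zero chain.

The translates of this chart by $G(C)$ cover $G(\mathbb C)$. Any 2-chain $\sigma$ can be cut into pieces supported in such translates. Hence $I(\partial\sigma,\omega)=0$.

Now suppose $v(c)=0$. Write $c$ as a sum of paths, whose endpoints lie in $G(C)$. Translate the paths so that they join into a single path. This changes neither $v(c)$ nor $I(c,\omega)$. The lift of this path to the universal cover $\operatorname{Lie}G(\mathbb C)$ is closed, so the path is a null-homotopic loop. It is therefore a boundary, and $I(c,\omega)=0$. ∎

Every $v$ with $\exp v\in G(C)$ equals $v(c)$ for some $c$: take a chain homologous, relative to the endpoints, to the path $t\mapsto\exp(tv)$. We obtain a linear map
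$$s_1:\mathcal P_1\to\mathcal I_1\otimes_RC,\qquad [G,v(c),\omega]\mapsto I(c,\omega).$$

### The invariant

**Lemma 6.** *Let $\alpha$ be a closed regular 1-form on a smooth connected affine $C$-variety $X$. Then $\alpha=a^*\omega$ for some morphism $a:X\to G$ and some invariant form $\omega$. For a 1-chain $c$ in $X(\mathbb C)$, the element*
$$[X,c,\alpha]:=[G,v(a_*c),\omega]$$
*is independent of these choices.*

*Proof.* Existence is classical. For curves it is Rosenlicht's theory of the generalised Jacobian, with a modulus bounding the poles of $\alpha$; for the general case see [FW]. We recall a short argument.

The semiabelian Albanese map $X\to G_0$ induces an isomorphism on $H^1_{\rm dR}$. Since $X$ is affine, it lifts to the universal vector extension $G_0^\natural$. The invariant forms on $G_0^\natural$ represent all of $H^1_{\rm dR}(G_0)$ [De, §10.1]. So $\alpha$ is the pull-back of an invariant form plus an exact form $df$. Take $G=G_0^\natural\times\mathbb G_a$, with $f$ as the last component of $a$.

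Given two choices, put $b=(a,a'):X\to G\times G'$ and $\eta=(\omega,-\omega')$, so that $b^*\eta=0$. The differences $b(x)-b(x')$ generate a connected algebraic subgroup $H$. For large $m$, the alternating sum map $X^{2m}\to H$ is surjective. It pulls $\eta$ back to zero, so $\eta|_H=0$ by generic smoothness. Since $b(X)$ lies in a coset of $H$, we have $v(b_*c)\in\operatorname{Lie}H(\mathbb C)$. Now apply (3). ∎

The symbol $[X,c,\alpha]$ is thus additive in $c$, linear in $\alpha$, functorial in $X$, and zero on boundaries. For disconnected $X$ we sum over the components.

For a 1-chain $c$ in $\mathbb R^N$, let $\nu:X_c\to\mathbb A^N_C$ be the normalisation of the Zariski closure of its support. Let $\tilde c$ be the lift of $c$, and put
$$\langle c,\alpha\rangle=[X_c,\tilde c,\nu^*\alpha].$$

Suppose a polynomial map $F$ over $C$ sends the support of $c$ into a smooth affine variety $X$ on which a polynomial form $\beta$ is closed. Functoriality for $F\circ\nu$ gives
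$$\langle c,F^*\beta\rangle=[X,F_*c,\beta].\tag{4}$$

We check the hypotheses of Proposition 4. For (D1), a polynomial map is either constant on a given component of $X_c$ or lifts to the normalisation of its image. For (D2), the hypothesis gives $\nu^*\alpha=0$.

For (D3), take a resolution $\pi$, over $R$, of the Zariski closure of the support of $\sigma$. Since $\pi$ is proper and birational, $\sigma$ lifts to a chain $\tilde\sigma$ of real points. The form $\pi^*\alpha$ is closed by Zariski density. After cutting $\tilde\sigma$, we may assume it is supported in an affine open subset $X$ defined over $R$. Then (D1) and (4) give
$$\langle\partial\sigma,\alpha\rangle=[X_C,\partial\tilde\sigma,\pi^*\alpha]=0.$$

Proposition 4 now provides $D_1:\mathcal S_2\otimes_RC\to\mathcal P_1$.

### Proof of Theorem B

By construction, $s_1\langle c,\alpha\rangle=I(c,\alpha)$. The elements $I(c,\theta)$ generate $\mathcal I_1$, because domains and integrands can be made bounded as in Lemma 2. Hence $s_1D_1u=\mathrm{id}$. Since $u$ is surjective, $u$ is bijective and $D_1$ is injective.

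For surjectivity, consider a symbol $[G,v(c),\omega]$. By additivity, we may assume $c$ is supported in an affine open subset $X\subset G$. Embed $X$ as a closed subvariety of $\mathbb A^M$, and extend $\omega|_X$ to a polynomial form $\beta$. Regard $c$ as a chain in $\mathbb R^{2M}$, and put $F(x,y)=x+iy$. By (4), the symbol equals $\langle c,F^*\beta\rangle$, which lies in the image of $D_1$.

Let $\mathcal S_2^\triangle$ be the group defined using only triangular maps. The bijection $u$ factors as a composite of surjections $\mathcal I_1\to\mathcal S_2^\triangle\to\mathcal S_2$. So $\mathcal S_2^\triangle=\mathcal S_2$, and Lemma 2 completes the proof. ∎

### Proof of Theorem A

We use Wüstholz's analytic subgroup theorem [Wü], in the following form [HW, Theorem 6.2].

> Let $G$ be a connected commutative algebraic group over $\overline{\mathbb Q}$, and let $v\in\operatorname{Lie}G(\mathbb C)$ satisfy $\exp v\in G(\overline{\mathbb Q})$. There is a connected algebraic subgroup $H$ over $\overline{\mathbb Q}$ such that $v\in\operatorname{Lie}H(\mathbb C)$ and every invariant form over $\overline{\mathbb Q}$ that annihilates $v$ vanishes on $H$.

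By (3), evaluation $\mathcal P_1\to\mathbb C$ is injective. The evaluation of $D_1[A]$ is the area of $A$. Both assertions therefore follow from Theorem B. ∎

**Example.** Let $R=\mathbb R$, $a>1$ and $b>0$. The region $\{1<x<a,\ 0<y<b/x\}$ has invariant $[\mathbb G_m,\log a,\,b\,dz/z]$. By (3), two such regions are equidecomposable exactly when their areas agree and $b/b'\in\mathbb Q$. So Theorem A fails for real coefficients.

## 5. Formal periods in all dimensions

For an affine variety $T\subset\mathbb A^N_C$, let $\Omega^\bullet(T)$ be the complex of polynomial forms, modulo those that pull back to zero on every smooth variety mapping to $T$. It is functorial in $T$, and it is the usual de Rham complex when $T$ is smooth.

A morphism from a smooth irreducible variety lands generically in the smooth locus of the closure of its image. It follows that $\Omega^n(T)=0$ for $n>\dim T$. For the same reason, a form of degree $\dim T$ that vanishes generically on $T$ is zero in $\Omega^\bullet(T)$.

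We use the standard description of relative de Rham cohomology [De], [HM, Ch. 3]. Choose $h$-hypercovers $X_\bullet\to X$ and $Y_\bullet\to Y$ by smooth affine varieties, with a compatible map $Y_\bullet\to X_\bullet$. Then $H^*_{\rm dR}(X,Y)$ is the cohomology of the mapping fibre of
$$\operatorname{Tot}\Omega^\bullet(X_\bullet)\to\operatorname{Tot}\Omega^\bullet(Y_\bullet).$$
By cohomological descent, the same construction with singular cochains computes singular cohomology. Morphisms of pairs and triples lift to suitable refinements of the hypercovers.

For affine $X$, let $\Omega^\bullet(X,Y)$ be the kernel of the surjection $\Omega^\bullet(X)\to\Omega^\bullet(Y)$. Pull-back gives a natural map, compatible with connecting maps,
$$\lambda:H^n(\Omega^\bullet(X,Y))\to H^n_{\rm dR}(X,Y).$$

**Lemma 7.** *The map $\lambda$ is surjective.*

*Proof.* Let $\widehat\Omega^\bullet_X$ be the de Rham complex of $\mathbb A^N$ completed along $X$. The composite
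$$\widehat\Omega^\bullet_X\to\Omega^\bullet(X)\to\operatorname{Tot}\Omega^\bullet(X_\bullet)$$
is a quasi-isomorphism. This is the comparison between Hartshorne's and Deligne's definitions of de Rham cohomology; see [Ha, Ch. IV] and [Bh, §5]. The same holds for $Y$. Passing to mapping fibres, we obtain an isomorphism onto $H^n_{\rm dR}(X,Y)$ that factors through $\lambda$. ∎

**Proposition 8.** *There is an isomorphism $D:\mathcal S\otimes_RC\to\widetilde{\mathcal P}$ compatible with evaluation.*

*Proof.* **Construction.** Let $c$ be an $n$-chain in $\mathbb R^N$ and $\alpha$ a polynomial $n$-form. Choose subvarieties $Y\subset X\subset\mathbb A^N_C$, of dimensions at most $n-1$ and $n$, that contain the supports of $\partial c$ and $c$ respectively. Then $\alpha$ is a cocycle in $\Omega^\bullet(X,Y)$. Put
$$\langle c,\alpha\rangle=(X,Y,\lambda[\alpha],[c]).$$
This is independent of $(X,Y)$, because the pair of Zariski closures of the supports maps to every other choice.

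The pairing is additive in $c$ and linear in $\alpha$, and functoriality gives (D1). If $\alpha$ vanishes on the cells of $c$, it is zero in $\Omega^n(X)$ for the minimal $X$. This gives (D2). The relation for a triple $(X,Y,\emptyset)$ gives
$$\langle\partial\sigma,\alpha\rangle=\langle\sigma,d\alpha\rangle,$$
so (D3) follows from (D2).

Proposition 4 now gives a map $D$ on each $\mathcal S_{n+1}\otimes_RC$. These maps are compatible with stabilisation, since for bounded $A$,
$$D[A\times[0,1]]=\langle A,d\theta\rangle=\langle\partial A,\theta\rangle=D[A].$$

**Injectivity.** Put $V=\mathcal S\otimes_RC$. For affine $T$, let $\mathrm{Ch}_\bullet(T)$ be the complex of semialgebraic chains in $T(\mathbb C)$. Define
$$\Omega^\bullet(T)\to\operatorname{Hom}(\mathrm{Ch}_\bullet(T),V),\qquad \alpha\mapsto\bigl(c\mapsto uI(c,\alpha)\bigr).\tag{5}$$
This is well defined, as one sees by stratifying $T$ into smooth varieties. It is natural in $T$, and it is a map of complexes by (2).

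The target of (5) computes singular cohomology with coefficients in $V$. Applying (5) to hypercovers gives maps
$$H^n_{\rm dR}(X,Y)\to H^n(X(\mathbb C),Y(\mathbb C);V)$$
for all pairs. They are compatible with morphisms and with connecting maps. Pairing with homology therefore defines a linear map $s:\widetilde{\mathcal P}\to V$.

Since (5) is also defined and natural on singular affine varieties, we have
$$s(X,Y,\lambda[\alpha],[c])=uI(c,\alpha).$$
Thus $sD=\mathrm{id}$. Moreover, composing (5) with volume gives ordinary integration, so $\operatorname{vol}\circ s$ is the period pairing. Hence $D$ is compatible with evaluation.

**Surjectivity.** Consider a symbol $(X,Y,\zeta,\gamma)$. By Jouanolou's trick, there is a torsor under a vector bundle on $X$ whose total space is affine. Pulling back to it, we may assume $X\subset\mathbb A^N$ is affine.

By Lemma 7, $\zeta=\lambda[\alpha]$ for a polynomial form $\alpha$. A nonzero multiple of $\gamma$ is represented by a chain $c$ in $X(\mathbb C)\subset\mathbb R^{2N}$ with boundary in $Y(\mathbb C)$. The map $F(x,y)=x+iy$ sends the Zariski closures in $\mathbb A^{2N}_C$ of the supports of $c$ and $\partial c$ into $X$ and $Y$. By functoriality,
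$$(X,Y,\zeta,[c])=\langle c,F^*\alpha\rangle,$$
which lies in the image of $D$. ∎

## 6. Maps that extend across the boundary

It remains to prove the following.

**Proposition 9.** *The natural map $\mathcal K\to\mathcal S$ is an isomorphism.*

Extra dimensions are needed here. For a plane set $K$, count the half-branches of $\partial K$ that lie on no smooth analytic curve, oriented outwards and weighted by their multiplicity in $\partial K$. This count is additive and invariant under the plane maps allowed in $\mathcal K$. It distinguishes the region under $y=x^{3/2}$, $0\le x\le1$, from every rectangle.

Null sets do not affect classes in $\mathcal K$. Indeed, if $N$ is compact and null and $Q$ is a distant cube, then
$$[K\cup N]+[Q\cup N]=[K\cup Q\cup N]=[K]+[Q\cup N].$$
Maps with Jacobian $-1$ are also permitted: multiply by $[0,1]$ and reflect that factor.

For bounded $A$, write $\{A\}\in\mathcal K$ for the class of its closure. For a bounded semialgebraic function $f$ on $A$, write $\{A,f\}$ for the class of the signed region under $f$. Thus $\{A,1\}=\{A\}$ and $\{A,-f\}=-\{A,f\}$.

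By Lemma 2, it suffices to show that $\{A\}=\{B\}$ whenever $A$ and $B$ are bounded and equidecomposable.

### Step 1. Three basic rules

- **(K1)** $\{\varphi A,f\}=\{A,(f\circ\varphi)|J\varphi|\}$ if $\varphi$ is a Nash diffeomorphism near $\bar A$.
- **(K2)** $\{A,f+g\}=\{A,f\}+\{A,g\}$ if $g$ is Nash on $\bar A$.
- **(K3)** Let $g\ge0$ and $h$ be Nash on $\bar A$, and let $Z=\{x\in A,\ 0<t<g(x)\}$. Then $\{Z,h(x)\}=\{A,gh\}$.

The first two follow from the maps $(\varphi x,t/|J\varphi|)$ and $(x,t+g(x))$. In (K3), both sides are additive in $h$ by (K2), so we may assume $h>0$ on $\bar A$. Then apply (K1) to $(x,t)\mapsto(x,h(x)t)$.

### Step 2. Elementary substitutions

We claim that if $p$ is elementary on $E$ and $h$ is Nash on $\overline{pE}$, then
$$\{pE,h\}=\{E,(h\circ p)|Jp|\}.\tag{6}$$

By (K1), it suffices to treat a monomial map. Put $\mu=\sum m_i\geq2$, so that $Jp=m_1\xi^{\mu-1}$. Put $A=pE$, with coordinates $y$, and regard $\xi=y_1^{1/m_1}$ as a function on $A$. Choose a constant $\ell>0$ with $\ell\le1/\xi$ on $A$.

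We compactify an infinite horn over $A$ by a weighted deformation to the normal cone. Define
$$W(a,b)=\{(y,w):y\in A,\ a<w<b\},$$
$$\Phi(y,w)=(y',z)=(y_1w^{m_1},\dots,y_kw^{m_k},1/w).$$
On $W(\ell,1/\xi+1)$ the product $\xi w$ is bounded, so this set has bounded image under $\Phi$. The density $h(y)\,|dy\,dw|$ becomes $\rho\,|dy'\,dz|$, where $\rho=h(y)z^{\mu-2}$ is bounded. For subregions of this horn we may therefore put
$$e(a,b)=\{\Phi W(a,b),\rho\}.$$

In the new coordinates, the translation $w\mapsto w+1$ becomes
$$(y',z)\mapsto\Bigl(y'_1(1+z)^{m_1},\dots,y'_k(1+z)^{m_k},\frac z{1+z}\Bigr).$$
This is a Nash diffeomorphism on $z>-1$, and it preserves the density. By (K1), $e(\ell,1/\xi)=e(\ell+1,1/\xi+1)$. Subtracting both sides from $e(\ell,1/\xi+1)$ gives
$$e(\ell,\ell+1)=e(1/\xi,1/\xi+1).$$

The left side is $\{A,h\}$, since $\Phi$ is a diffeomorphism on $w>0$. For the right side, use
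$$\Psi(\xi,x_2,\dots,x_k,t)=(t^{m_1},t^{m_2}x_2,\dots,t^{m_k}x_k,\xi/t).$$
This is a Nash diffeomorphism on $t>0$, including across $\xi=0$. For $\xi>0$ it equals $\Phi(p(\xi,x),t/\xi)$. By (K1), the right side is the class of the region $\{(\xi,x)\in E,\ 1<t<1+\xi\}$ with density $(h\circ p)Jp/\xi$. This density is Nash on $\bar E$ because $\mu\ge2$. Rule (K3) now gives (6).

### Step 3. Additivity and Newton–Leibniz

Let $A=\bigsqcup p_jE_j$ as in Lemma 1, and suppose each $f\circ p_j$ is Nash on $\bar E_j$. Apply (6), with $h=1$ and the maps $p_j\times\mathrm{id}$, to the positive and negative regions under $f$. Then (K3) gives
$$\{A,f\}=\sum_j\{E_j,(f\circ p_j)|Jp_j|\}.\tag{7}$$
The same formula holds with extra factors $[0,1]^m$, on which the $p_j$ act as the identity.

Apply Lemma 1 to two functions at once. Then (7) and (K2) show that $\{A,f\}$ is additive in *all* bounded semialgebraic $f$.

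Next let $Z=\{x\in U,\ a<t<b\}$ be a bounded cell, and let $F$ be Nash on $\bar Z$. For a large constant $L$, the map $(x,t)\mapsto(x,F+Lt)$ is a local diffeomorphism near $\bar Z$. It is injective on $\bar Z$, since $F$ is Lipschitz there. So it is a diffeomorphism near $\bar Z$, and (K1) gives
$$\{Z,\partial_tF+L\}=\{U,F|_b+Lb\}-\{U,F|_a+La\}.$$
Subtracting the same identity for $F=0$ yields
$$\{Z,\partial_tF\}=\{U,F|_b-F|_a\}.\tag{8}$$

### Step 4. Arbitrary Nash substitutions

We now let functions and forms depend on parameters $z\in[0,1]^m$. The differential $d$ does not act on the parameters, and $\{E,f\,dx\}$ means $\{E\times[0,1]^m,f\}$. We extend this notation additively to top-dimensional chains.

Let $E\subset\mathbb R^k$ be bounded, let $q:\bar E\to\mathbb R^k$ be Nash, and let $f$ be Nash on $\bar E\times[0,1]^m$. Define, almost everywhere,
$$(q_*f)(y,z)=\sum_{x\in E,\ q(x)=y}\operatorname{sgn}Jq(x)\,f(x,z).$$
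This function is bounded and has bounded support. Write $\{q_*f\}$ for the class of the signed region under it. We prove, for all $m$ and by induction on $k$, that
$$\{q_*f\}=\{E,f\,Jq\,dx\}.\tag{9}$$
The case $k=0$ is trivial. Assume (9) in dimension $k-1$.

**(a) Stokes' formula.** Let $b$ be a $k$-chain in $\mathbb R^k$. Suppose $\partial b=\sum\pm(r_j)_*M_j$, with $M_j\subset\mathbb R^{k-1}$ bounded and $r_j$ Nash on $\bar M_j$. Let $\beta$ be a $(k-1)$-form with parameters that is Nash near the support of $b$ and near all $r_j(\bar M_j)$. Then
$$\{b,d\beta\}=\sum\pm\{M_j,r_j^*\beta\}.$$

To prove this, we may assume $\beta=P\,dy_2\wedge\dots\wedge dy_k$. Let $\pi$ be the projection omitting $y_1$. By (8), the left side is the class of the function obtained by summing $P$, with signs, over the points of $\partial b$ in each fibre of $\pi$. That function is $\sum\pm(\pi r_j)_*(P\circ r_j)$. Now apply (9) in dimension $k-1$.

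**(b) The case $f=g(q(x),z)$, with $g$ Nash near $q(\bar E)\times[0,1]^m$.** After cutting $E$ and translating, we may assume that $q(\bar E)$ lies in a closed ball about $0$ on which $g$ is Nash. Introduce one more parameter $t\in[0,1]$, and put
$$\eta=t^{k-1}g(ty,z)\sum_i(-1)^{i-1}y_i\,dy_1\wedge\dots\wedge\widehat{dy_i}\wedge\dots\wedge dy_k.$$
Then $d\eta=\partial_t\bigl(t^kg(ty,z)\bigr)\,dy$.

Write the cells of $\partial E$ as graphs over coordinate hyperplanes and apply Lemma 1. This gives $\partial E=\sum\pm(r_j)_*M_j$ as in (a), with $r_j(\bar M_j)\subset\bar E$. Using (8) in the variable $t$, and (a) for both $q_*E$ and $E$, we obtain
$$\{q_*E,g\,dy\}=\{q_*E,d\eta\}=\sum\pm\{M_j,(qr_j)^*\eta\}=\{E,d(q^*\eta)\}=\{E,q^*(g\,dy)\}.$$
This is (9) in the present case.

**(c) The general case.** If $Jq=0$ on $E$, both sides vanish. After cutting $E$, we may therefore assume that $q:E\to qE$ is a diffeomorphism whose Jacobian has constant sign $\epsilon$.

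Apply Lemma 1 to the components of $q^{-1}$. We get $qE=\bigsqcup p_jE_j$, with $r_j=q^{-1}p_j$ Nash on $\bar E_j$. By (7) and the chain rule,
$$\{q_*f\}=\sum_j\{E_j,\ \epsilon\,(f\circ r_j)|Jp_j|\,dx\}=\sum_j\{E_j,\ ((fJq)\circ r_j)|Jr_j|\,dx\}.$$
By (b), applied to the maps $r_j$ and the function $g=fJq$, the last sum equals
$$\sum_j\{r_jE_j,fJq\,dx\}=\{E,fJq\,dx\}.$$
This completes the induction.

### Conclusion

Let $\varphi:A\to B$ be a Nash diffeomorphism of bounded connected open sets, with Jacobian $\pm1$. Apply Lemma 1 to its components, and put $q_j=\varphi\circ p_j$. Each $q_j$ is Nash on $\bar E_j$ and injective on $E_j$, and $|Jq_j|=|Jp_j|$. By (7) and (9),
$$\{A\}=\sum_j\{E_j,|Jp_j|\}=\sum_j\{E_j,|Jq_j|\}=\sum_j\{q_jE_j\}=\{B\}.$$
This proves Proposition 9. ∎

The isomorphisms of Theorem C are Lemma 3 and Propositions 8 and 9, and its last assertion follows from Lemma 2. For the Corollary, note that $\mathcal S\to\mathbb R$ is injective if and only if $\mathcal S\oplus i\mathcal S\to\mathbb C$ is. So the three conjectures are equivalent. By Theorem A, compact plane sets over $\mathbb R_{\rm alg}$ of equal area have the same class in $\mathcal S\cong\mathcal K$. ∎
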